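# The isoperimetric profile of a group is almost monotone

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gromov asked whether the isoperimetric profile $I$ of every infinite finitely generated group is bounded by a constant multiple of its greatest nondecreasing minorant $I_\uparrow$. We prove that $I\le 2I_\uparrow$ on every infinite connected locally finite vertex-transitive graph. For every infinite finitely generated group that is not virtually cyclic, we prove that $I(n)/I_\uparrow(n)\to1$. The second result uses a version of Gromov's polynomial growth theorem for Følner functions: doubling at one large scale forces virtual nilpotence. We also show that every infinite finitely generated group has an enumeration whose initial segments are isoperimetrically optimal up to an absolute constant, and we answer Hume's question on Dirichlet and Neumann profiles for all exponents.

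## 1. Introduction

All ambient graphs are infinite, connected and locally finite. For a vertex set $A$, let $\partial A$ be the set of vertices outside $A$ with a neighbour in $A$. Put $N[A]=A\cup\partial A$ and $b(A)=|\partial A|$. Define
$$I(n)=\min_{|A|=n}b(A),\qquad I_\uparrow(n)=\min_{m\ge n}I(m).$$
Replacing $b(A)$ by the number $b_E(A)$ of edges leaving $A$ gives the edge profiles $I_E$ and $I_{E,\uparrow}$. In a graph of degree $\Delta$ we have $b\le b_E\le\Delta b$.

Throughout, $G$ is an infinite group with a finite symmetric generating set $S\not\ni e$, and $\Delta=|S|$. Its Cayley graph joins $x$ to $xs$ for $s\in S$, so left translations are automorphisms. Gromov [Gr, p. 501] asked whether $I/I_\uparrow$ is bounded for every such group.

### Previous results

The best previous results that we know are due to Mukherjee [M1]. He proved that the ratio is $O(\log n)$ on every vertex-transitive graph, and $O(\log\log n)$ on groups of exponential growth. Boundedness is immediate for nonamenable groups. He proved it for elementary amenable groups, branch groups, direct products of infinite groups, wreath products and certain topological full groups. For these classes he also constructed nested sets of every large cardinality whose boundaries are optimal up to a constant depending on $(G,S)$.

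For groups of polynomial growth of degree at least two, the sharp asymptotics of [M2] give $I/I_\uparrow\to1$. These extend work of Ruzsa and of Barber and Erde on $\mathbb Z^d$; see [BE].

### New results

We answer Gromov's question in full.

**Theorem A (triangle inequality).** *On a vertex-transitive graph, if $k,m,n$ are positive integers with $|k-m|\le n\le k+m$, then*
$$I(n)\le I(k)+I(m).$$
*In particular, $I(n)\le2I_\uparrow(n)$ and $I_E(n)\le2\Delta I_{E,\uparrow}(n)$ for all $n\ge1$.*

The proof is elementary. Our finer results use the structure theorem for approximate groups. Define the Følner function by
$$\Phi(t)=\min\{|A|:\ 0<|A|<\infty,\ b(A)\le|A|/t\},$$
with $\min\varnothing=\infty$.

**Theorem B (Følner doubling).** *For all $\lambda>2$ and $K\ge1$ there is $t_0=t_0(\lambda,K)\ge 1$, independent of $(G,S)$, with the following property. If*
$$\Phi(\lambda t)\le K\Phi(t)<\infty$$
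*for a single $t\ge t_0$, then $G$ has a finite-by-nilpotent subgroup of index at most $t_0$. In particular, $\Phi(\lambda t)/\Phi(t)\to\infty$ whenever $G$ is amenable and not virtually nilpotent.*

One-scale theorems of this kind were known for the volume of balls [BGT, BT] and for the entropy of random walks [Bl]. The Følner function is not controlled from above by volume growth: it can grow arbitrarily fast in groups of intermediate growth [Er].

**Theorem C (the asymptotic constant).** *If $G$ is not virtually cyclic, then*
$$\lim_{n\to\infty}\frac{I(n)}{I_\uparrow(n)}=\lim_{n\to\infty}\frac{I_E(n)}{I_{E,\uparrow}(n)}=1.$$
*If $G$ is virtually cyclic, then $I(n)\le\frac32I_\uparrow(n)-1$ for all large $n$. The constant $\frac32$ is best possible.*

**Theorem D (nested sets).** *There is an absolute constant $C$ such that, for every $(G,S)$:*

1. *every finite $A\subset G$ can be ordered so that each initial segment $P$ satisfies $b(P)\le Cb(A)$;*
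2. *there is an enumeration $G=\{g_1,g_2,\dots\}$ with $b(\{g_1,\dots,g_n\})\le CI_\uparrow(n)$ for all $n\ge1$.*

In Section 7 we prove an $\ell^p$ analogue of Gromov's comparison (Theorem E). It answers Hume's Question 1.1 in [Hu] for all $p\in[1,\infty]$. The case $p=1$ was proved in [M1].

Comparing an extremal set with its translates is the classical method of atoms [Wa, HLST], which [M1] applied to Gromov's question. The new point in Theorem A is to uncross a *pair* of sets while conserving their total boundary, so that no loss accumulates across scales. The constants in Theorems B and D are ineffective, because those in [BGT] are.

## 2. Proof of Theorem A

A *padded set* is a pair $(A,A^+)$ of finite vertex sets with $N[A]\subseteq A^+$. The set $A$ may be empty. The *width* of the pair is $|A^+|-|A|$, which is at least $b(A)$.

**Lemma 2.1.** *Let $(A,A^+)$ and $(B,B^+)$ be padded sets of total width $T$. Each of the following lines consists of two padded sets of total width $T$:*
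$$(A\cup B,\ A^+\cup B^+),\qquad (A\cap B,\ A^+\cap B^+);\tag{U}$$
$$(A\setminus B^+,\ A^+\setminus B),\qquad (B\setminus A^+,\ B^+\setminus A).\tag{V}$$

*Proof.* The pairs in (U) are clearly padded sets, and their total width is $T$ by inclusion–exclusion.

For (V), let $x\in A\setminus B^+$ and $y\in N[\{x\}]$. Then $y\in A^+$. Also $y\notin B$, since otherwise $x\in N[B]\subseteq B^+$. So the first pair is a padded set, and by symmetry so is the second. Finally,
$$|A\setminus B^+|-|B^+\setminus A|=|A|-|B^+|,\qquad |B\setminus A^+|-|A^+\setminus B|=|B|-|A^+|.\tag{1}$$
Adding these identities shows that the total width is $T$. ∎

*Proof of Theorem A.* Put $T=I(k)+I(m)$. Call two padded sets $(A,A^+)$, $(B,B^+)$ a *configuration* if their total width is $T$ and
$$|A|+|B|\ge n,\qquad |A|-|B^+|\le n,\qquad |B|-|A^+|\le n.\tag{2}$$
Configurations exist: take $A$ and $B$ attaining $I(k)$ and $I(m)$, with $A^+=N[A]$ and $B^+=N[B]$.

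Choose a configuration that minimizes $|A|+|B|$ and, subject to this, minimizes $\min(|A|,|B|)$. Assume $|B|\le|A|$. We claim that $B$ is empty.

Suppose not. Then $A$ is finite and nonempty, so there is a vertex $v\in\partial A$. The conditions on a configuration involve only the four cardinalities. We may therefore apply an automorphism to $(B,B^+)$ alone and assume that $v\in B$. Put
$$d=|A\setminus B^+|+|B\setminus A^+|.$$

*Case 1: $d\ge n$.* By (1), the pairs in (V) form a configuration. Since $v\in B\cap A^+$, we have $d<|A|+|B|$. This contradicts the first minimality condition.

*Case 2: $d<n$.* We have $(A\cup B)\setminus(A^+\cap B^+)=(A\setminus B^+)\cup(B\setminus A^+)$. Hence
$$|A\cup B|-|A^+\cap B^+|\le d<n.$$
Also $|A\cap B|-|A^+\cup B^+|\le0$ and $|A\cup B|+|A\cap B|=|A|+|B|$. Thus the pairs in (U) form a configuration with the same sum of cardinalities. Since $v\in B\setminus A$, we have $|A\cap B|<|B|$. This contradicts the second minimality condition.

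So $B=\varnothing$, and (2) gives $0\le|A|-n\le|B^+|$. Let $P$ be any $n$-point subset of $A$. Since $N[P]\subseteq A^+$,
$$I(n)\le b(P)\le|A^+|-n\le|A^+|-|A|+|B^+|=T.$$

Taking $k=m\ge n$ gives $I(n)\le2I_\uparrow(n)$. The edge estimate follows from $b\le b_E\le\Delta b$. ∎

## 3. Proof of Theorem B

From now on we work in the Cayley graph of $(G,S)$. We write $|w|$ for the word length of $w\in G$. For real $v\ge1$, put
$$\psi(v)=\min\{b(A)/|A|:\ 1\le|A|\le v\}.$$
The group is amenable exactly when $\psi(v)\to0$. We shall use the following elementary facts about finite sets.

* **(F1)** $\sum_{g\in G}|A\cap gF|=|A||F|$.
* **(F2)** $|Aw\setminus A|\le|w|\,b(A)$. Indeed, this holds for $w\in S$, and the left side is subadditive in $w$.
* **(F3)** $b(A\cup F)\le b(A)+b(F)$, and likewise for $b_E$. Taking disjoint translates shows that $I$ and $I_E$ are subadditive.
* **(F4)** $n\psi(n)\le I(n)$, and $I_\uparrow(n)\le2v\psi(v)$ whenever $n\le v$. For the second bound, take $\lceil v/|F|\rceil$ disjoint translates of a set $F$ attaining $\psi(v)$.
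* **(F5)** Given $\beta$ and $r$, every sufficiently large finite set $A$ with $b(A)\le\beta$ contains a ball of radius $r$. Indeed, only boundedly many vertices lie within distance $r$ of $\partial A$.

We use two published theorems, both valid in an arbitrary group.

**The noncommutative Balog–Szemerédi–Gowers theorem** [Ta, Theorem 5.2]. *For every $\delta>0$ there is $K$ with the following property. Let $A,B$ be finite nonempty sets of equal size, and suppose that $xy=x'y'$ has at least $\delta|A|^3$ solutions with $x,x'\in A$ and $y,y'\in B$. Then there are $A'\subseteq A$ and $B'\subseteq B$ with $|A'|,|B'|\ge|A|/K$ and $|A'B'|\le K|A|$.*

**The Breuillard–Green–Tao theorem** [BGT, Corollary 1.7]. *If $A,B$ are finite nonempty sets with $|AB|\le K|A|^{1/2}|B|^{1/2}$, then $A$ is covered by $O_K(1)$ cosets $Hx$ of a finitely generated finite-by-nilpotent subgroup $H$. In particular, $H$ is virtually nilpotent.*

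Define the *energy* of a finite set $A$ by
$$\mathcal E(A)=\sum_{g\in G}|A\cap gA|^2.$$
It counts the solutions of $xy=x'y'$ with $x,x'\in A$ and $y,y'\in A^{-1}$.

**Lemma 3.1.** *For every $\delta>0$ there is $M=M(\delta)\ge1$ with the following property. If a finite nonempty $A\subset G$ satisfies $\mathcal E(A)\ge\delta|A|^3$ and $b(A)\le|A|/M$, then $G$ has a finite-by-nilpotent subgroup of index at most $M$.*

*Proof.* The two quoted theorems give $c=c(\delta)\in(0,1]$, a finite-by-nilpotent subgroup $H$, and $x\in G$ with $|A\cap Hx|\ge c|A|$.

Let $Hy$ be any coset, and take a shortest path from $x$ to $Hy$. Its vertices lie in distinct right cosets of $H$. Otherwise we could shorten it by translating a final segment by an element of $H$. The left $H$-translates of this path are therefore pairwise disjoint. Each translate that starts in $A$ either ends in $A$ or meets $\partial A$. Hence
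$$|A\cap Hy|\ge|A\cap Hx|-b(A).$$
Take $M=2/c$. Then every right coset of $H$ contains at least $|A|/M$ points of $A$, so there are at most $M$ cosets. ∎

*Proof of Theorem B.* Put
$$\delta=\frac{\lambda-2}{2\lambda K},\qquad t_0=\max\Big\{M(\delta),\frac1{\lambda-2}\Big\},\qquad \varepsilon=\frac1{\lambda t}.$$
Since $t\ge t_0$, we have $\varepsilon\le(\lambda-2)/2$. Choose $A$ with $|A|=\Phi(\lambda t)$ and $b(A)\le\varepsilon|A|$, and put $A_g=A\cap gA$. Since $N[A_g]\subseteq N[A]\cap gN[A]$, (F1) gives
$$\sum_g|A_g|=|A|^2,\qquad \sum_g b(A_g)\le|N[A]|^2-|A|^2\le(2\varepsilon+\varepsilon^2)|A|^2.$$

If $|A_g|<\Phi(t)$, then $|A_g|\le t\,b(A_g)$ by the definition of $\Phi$. Thus
$$\sum_{g:\ |A_g|\ge\Phi(t)}|A_g|\ \ge\ \Big(1-\frac{2+\varepsilon}{\lambda}\Big)|A|^2\ \ge\ \frac{\lambda-2}{2\lambda}|A|^2.$$
Every term on the left is at least $\Phi(t)\ge|A|/K$. Therefore $\mathcal E(A)\ge\delta|A|^3$. As $\varepsilon\le1/M(\delta)$, Lemma 3.1 applies. ∎

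**Corollary 3.2.** *Let $K\ge1$ and $J(K)=6t_0(3,K)$. Suppose that $G$ has no finite-by-nilpotent subgroup of index at most $J(K)$. If $\psi(v)<1/J(K)$, then $v/K\ge1$ and $\psi(v/K)\le3\psi(v)$.*

*Proof.* Put $t=1/(3\psi(v))$. Then $t\ge t_0(3,K)$ and $\Phi(t)\le\Phi(3t)\le v$. By Theorem B, $\Phi(t)<\Phi(3t)/K\le v/K$. Hence $v/K\ge 1$ and $\psi(v/K)\le1/t$. ∎

## 4. Heights and small overlaps

A finite-by-nilpotent subgroup of finite index in $G$ has an infinite finitely generated nilpotent quotient, so it maps onto $\mathbb Z$. We treat this case by slicing, as in [M1, §6.1], keeping the constants independent of $S$.

**Lemma 4.1.** *Let $H\le G$ have index $k$, and let $\pi:H\to\mathbb Z$ be a surjective homomorphism. Let $A\subset G$ be finite and nonempty.*

1. *$A$ can be ordered so that each initial segment $P$ has $b(P)\le(1+8k^2)b(A)$.*
2. *There is $g\in G$ with $0<|A\cap gA|\le4k^2b(A)$.*

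*Proof.* Choose a set $R$ of representatives for the right cosets of $H$, each of length at most $k-1$. Define the *height* by $h(ur)=\pi(u)$ for $u\in H$ and $r\in R$. Then $h(ux)=\pi(u)+h(x)$ for all $u\in H$ and $x\in G$. Consequently
$$L=\max_{x\in G,\ s\in S}\big(h(xs)-h(x)\big)$$
is attained with $x\in R$. It is a positive integer, and heights change by at most $L$ along edges. Write a maximizing edge as $r_1s=wr_2$, with $r_1,r_2\in R$ and $w\in H$. Then $\pi(w)=L$ and $|w|\le2k-1$.

For $r\in R$, the element $w_r=r^{-1}wr$ has length at most $4k$. Right multiplication by $w_r$ preserves $Hr$ and increases heights by $L$. For any integer $c$, the points of $A\cap Hr$ with heights in $[c,c+L)$ therefore lie in distinct infinite cosets $x\langle w_r\rangle$. Each of these cosets contains a point of $Aw_r\setminus A$. By (F2),
$$|A\cap Hr\cap\{c\le h<c+L\}|\le4k\,b(A).\tag{3}$$

For part 1, order $A$ by nondecreasing height. If the last point of $P$ has height $c$, then
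$$\partial P\subseteq\partial A\cup\big(A\cap\{c\le h\le c+L\}\big).$$
Apply (3) twice in each of the $k$ cosets.

For part 2, choose $g\in H$ with $A\cap gA\ne\varnothing$ and $\pi(g)$ as large as possible. Suppose $y=gx$ with $x,y\in A$. If $z\in A\cap Hy$, then $zx^{-1}\in H$ and $z\in A\cap zx^{-1}A$. Hence
$$h(z)-h(x)=\pi(zx^{-1})\le\pi(g)=h(y)-h(x).$$
So every $y\in A\cap gA$ has maximal height in $A\cap Hy$. Apply (3) once in each coset. ∎

**Lemma 4.2.** *For every $(G,S)$ and $\delta>0$ there is $\eta>0$ such that every finite nonempty $A$ with $b(A)\le\eta|A|$ has a translate satisfying $0<|A\cap gA|\le\delta|A|$.*

*Proof.* If $G$ is virtually nilpotent, use Lemma 4.1(2). Otherwise take $\eta=1/M(\delta)$. If every nonempty $A\cap gA$ had more than $\delta|A|$ points, then (F1) would give $\mathcal E(A)\ge\delta|A|^3$. This contradicts Lemma 3.1. ∎

## 5. Proof of Theorem C

### Groups that are not virtually cyclic

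If $G$ is nonamenable, (F3) and Fekete's lemma give $I(n)/n\to c$, where $c=\inf_m I(m)/m>0$. Since $I_\uparrow(n)\ge cn$, the ratio tends to $1$. The same argument applies to $I_E$.

Now suppose that $G$ is amenable and not virtually cyclic.

**Step 1: if $r_n\ge1$ are integers with $r_n=o(n)$, then $I(r_n)=o(I_\uparrow(n))$.**

There is $C_1$ such that, for each fixed $K\ge1$ and all sufficiently large $n$,
$$\psi(n/K)\le C_1\sqrt K\,\psi(n).$$
If $G$ is not virtually nilpotent, this follows from Corollary 3.2. Otherwise $G$ has polynomial growth of some degree $d\ge2$, and it follows from the classical estimate $\psi(v)\asymp v^{-1/d}$. The lower bound in that estimate is the inequality of [CSC], and balls give the upper bound.

For large $n$ we have $r_n\le n/K$. Theorem A and (F4) then give
$$I(r_n)\le2I_\uparrow(r_n)\le\frac{4n}K\,\psi(n/K)\le\frac{4C_1}{\sqrt K}\,I(n)\le\frac{8C_1}{\sqrt K}\,I_\uparrow(n).$$
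Since $K$ is arbitrary, Step 1 follows.

**Step 2: there is a set $Q$ with $b(Q)\le I_\uparrow(n)$ and $(1-o(1))n\le|Q|<n$.**

Choose $A$ of least cardinality subject to $|A|\ge n$ and $b(A)=I_\uparrow(n)$. By (F4), $b(A)/|A|\le2\psi(n)\to0$. Lemma 4.2 therefore gives $g$ with $0<|A\cap gA|=o(|A|)$. By Lemma 2.1,
$$b(A\setminus N[gA])+b(gA\setminus N[A])\le2b(A).$$
One of these two sets, call it $Q$, has $b(Q)\le b(A)$. Moreover,
$$|A|-|A\cap gA|-b(A)\le|Q|<|A|.$$
The choice of $A$ forces $|Q|<n$, while $|Q|\ge(1-o(1))|A|\ge(1-o(1))n$.

**Conclusion.** By (F3) and the two steps,
$$I(n)\le b(Q)+I(n-|Q|)\le(1+o(1))I_\uparrow(n).$$

For edge profiles, run Step 2 with $b_E$ and $I_{E,\uparrow}$. The chosen set still has $b(A)/|A|\le 2\Delta\psi(n)\to0$. Use the inequality
$$b_E(A\setminus gA)+b_E(gA\setminus A)\le2b_E(A),$$
which is checked edge by edge. Step 1 gives $I_E(r_n)\le\Delta I(r_n)=o(I_{E,\uparrow}(n))$, and we conclude as before.

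### Virtually cyclic groups

Let $\langle z\rangle\cong\mathbb Z$ have finite index in $G$. Take $h$ and $L$ as in Lemma 4.1, with $\pi(z)=1$. The slabs $\Sigma_c=\{c\le h\le c+L\}$, for $c\in\mathbb Z$, are finite translates of one another, and consecutive slabs overlap.

Call a set *lower* if it differs from $\{h\le0\}$ by finitely many points, and *upper* if its complement is lower. Such sets have finite boundary. Conversely, an infinite set with infinite complement and finite boundary is lower or upper. Indeed, every slab far from its boundary is either contained in it or disjoint from it.

Let $\kappa$ be the least boundary size of a lower set, and call a lower set *tight* if it attains $\kappa$. The operation $V\mapsto G\setminus N[V]$ exchanges lower and upper sets, and
$$\partial(G\setminus N[V])\subseteq\partial V.\tag{4}$$
So $\kappa$ is also the least boundary size of an upper set.

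**(a) $I_\uparrow(n)\ge2\kappa$ for large $n$.** By (F5), a sufficiently large finite set $A$ with $b(A)<2\kappa$ would contain a slab $\Sigma_c$. The lower set $A\cup\{h\le c\}$ would have boundary inside $\partial A\cap\{h>c+L\}$. The upper set $A\cup\{h\ge c+L\}$ would have boundary inside $\partial A\cap\{h<c\}$. This gives $b(A)\ge2\kappa$, a contradiction.

**(b) If $U,V$ are tight, then $U\cup V$ and $U\cap V$ are tight, and $N[U\cap V]=N[U]\cap N[V]$.** Counting vertex by vertex gives
$$|(N[U]\cup N[V])\setminus(U\cup V)|+|(N[U]\cap N[V])\setminus(U\cap V)|=2\kappa.$$
The two sets on the left contain $\partial(U\cup V)$ and $\partial(U\cap V)$ respectively. Each of these boundaries has at least $\kappa$ points, so both inclusions are equalities.

**(c) Every vertex $v$ lies in the boundary of a tight set.** Some translate $V$ of a tight set has $v\in\partial V$. If $V$ is lower, it is tight. If $V$ is upper, then (4) must be an equality, and $G\setminus N[V]$ is the required tight set.

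**(d) If $U\subsetneq U'$ are tight and no tight set lies strictly between them, then $|U'\setminus U|\le\kappa$.** Otherwise there is $v\in U'\setminus N[U]$. Choose a tight set $V$ with $v\in\partial V$. By (b), the set $W=(U\cup V)\cap U'$ is tight, and $v\in N[W]\setminus W$. Thus $U\subsetneq W\subsetneq U'$, a contradiction.

Now fix $n$ and an upper set $V$ with $b(V)=\kappa$. Translating a tight set by powers of $z$ gives tight sets $U_0\subset U_1$ with $U_0\cap V=\varnothing$ and $|U_1\cap V|\ge n$. Take a maximal chain of tight sets between them, and let $U$ be its first member with $|U\cap V|\ge n$. By (d), $|U\cap V|\le n+\kappa-1$. Also $b(U\cap V)\le2\kappa$.

Deleting a point increases $b$ by at most one, so $I(n)\le3\kappa-1$. Together with (a), this gives $I(n)\le\frac32I_\uparrow(n)-1$ for large $n$.

For sharpness, take $G=\mathbb Z\times\mathbb Z/q$ and $S=(\{-1,0,1\}\times\mathbb Z/q)\setminus\{(0,0)\}$. The case $q=2$ appears in [M1, §2]. If $|A|=n$, then $N[A]$ consists of at least $\lceil n/q\rceil+2$ full columns, and equality is attainable. Hence
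$$I(n)=q\lceil n/q\rceil+2q-n.$$
So $I_\uparrow\equiv2q$, while $I(n)=3q-1$ whenever $n\equiv1\pmod q$. Letting $q\to\infty$ shows that $\frac32$ cannot be lowered. ∎

## 6. Proof of Theorem D

The averaging and stacking below adapt [M1, §5.2]. Corollary 3.2 makes them apply to every group.

**Part 1.** Let $J=J(6)\ge6$ be the absolute constant from Corollary 3.2. We prove part 1 with the constant $C_0=1+8J^2$. If $G$ has a finite-by-nilpotent subgroup of index at most $J$, use Lemma 4.1(1). Assume that it has none.

*Claim. For real $v\ge1$, every set $A$ with $|A|\le v$ can be ordered so that $|A\cap\partial P|\le Jv\psi(v)$ for each initial segment $P$.*

We use induction on $\lfloor v\rfloor$. If $\psi(v)\ge1/J$, any order works. Otherwise put $u=v/6$. Corollary 3.2 gives $u\ge1$ and $\psi(u)\le3\psi(v)$.

Let $F$ attain $\psi(u)$. For every finite nonempty $Y$, (F1) gives
$$\sum_g|Y\cap g\partial F|=\psi(u)\sum_g|Y\cap gF|.$$
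So some $g$ satisfies $Y\cap gF\ne\varnothing$ and $|Y\cap g\partial F|\le\psi(u)|Y\cap gF|$. Start with $Y_1=A$. While $Y_i$ is nonempty, choose such an element $g_i$ for $Y_i$ and put
$$A_i=Y_i\cap g_iF,\qquad Z_i=Y_i\cap g_i\partial F,\qquad Y_{i+1}=Y_i\setminus g_iN[F].$$
This partitions $A$ into the sets $A_i$ and the set $Z=\bigcup_iZ_i$. Each $A_i$ has at most $u$ points, no edge joins distinct sets $A_i$, and $|Z|\le v\psi(u)\le3v\psi(v)$.

List $A_1,A_2,\dots$ in turn, each in the order given by induction, and then list $Z$. An initial segment $P$ contains a nonempty proper part of at most one $A_i$. Every point of $A\cap\partial P$ lies in $Z$ or in $A_i\cap\partial(P\cap A_i)$ for this $i$. Therefore
$$|A\cap\partial P|\le3v\psi(v)+Ju\psi(u)\le(3+J/2)\,v\psi(v)\le Jv\psi(v).$$
This proves the claim.

Take $v=|A|$. Since $|A|\psi(|A|)\le b(A)$ and $\partial P\setminus A\subseteq\partial A$, we obtain $b(P)\le(1+J)b(A)$.

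**Part 2.** Fix an auxiliary enumeration of $G$. Put $\beta_i=2^i\Delta$ for $i\ge0$, and $W_0=\varnothing$.

As long as $\beta_i<\sup I_\uparrow$, perform the following stage. Choose a finite set $F_i$ of largest cardinality with $b(F_i)\le\beta_i$. Such a set exists because $I_\uparrow$ eventually exceeds $\beta_i$. Append to $W_i$ a disjoint translate of $F_i$, in the order from part 1. Then append the first missing element of the auxiliary enumeration. Call the result $W_{i+1}$.

Whenever $W_i$ is defined,
$$b(W_i)\le2\beta_i,\qquad I_\uparrow(n)\ge\beta_i/2\quad\text{for all }n>|W_i|.\tag{5}$$
The first bound follows from $b(W_{i+1})\le b(W_i)+\beta_i+\Delta$. For $i\ge1$, the second follows from the maximality of $F_{i-1}$. For $i=0$, it follows from Theorem A, since $I(1)=\Delta$.

Every set formed during stage $i$ has boundary at most $(C_0+3)\beta_i$. By (5), this is at most $2(C_0+3)I_\uparrow(n)$, where $n$ is its cardinality. If $I_\uparrow$ is unbounded, the stages continue forever and enumerate $G$.

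Otherwise we reach a first $i$ with $\beta_i\ge\sup I_\uparrow$. There are then arbitrarily large finite sets with boundary at most $\beta_i$. By (F5), suitable translates of them form an exhaustion
$$W_i=V_0\subset V_1\subset V_2\subset\cdots$$
of $G$ with $b(V_j)\le\beta_i$ for $j\ge1$. List each $V_{j+1}\setminus V_j$ in the order induced by the ordering of $V_{j+1}$ from part 1. Each resulting set has the form $V_j\cup P$, where $P$ is an initial segment of $V_{j+1}$. Its boundary is at most $(2+C_0)\beta_i$, and (5) applies again.

Thus $C=2(C_0+3)$ works in both parts. ∎

## 7. The $\ell^p$ profiles

For $1\le p<\infty$ and finitely supported $f:G\to\mathbb R$, put
$$\|\nabla f\|_p^p=\sum_{x\in G,\ s\in S}|f(xs)-f(x)|^p,\qquad \mu_p(v)=\inf_{0<|\operatorname{supp}f|\le v}\frac{\|\nabla f\|_p}{\|f\|_p}.$$
The function $\mu_p$ is positive and nonincreasing, and it tends to zero exactly when $G$ is amenable. Up to normalization, $\mu_2^2$ is the spectral profile.

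**Theorem E.** *Let $1\le p<\infty$.*

1. *If $G$ is not virtually nilpotent, then for every $K\ge1$ we have $\mu_p(v)\le16\mu_p(Kv)$ for all sufficiently large $v$.*
2. *For every $G$ there is $C=C(G,S,p)$ such that $u\mu_p(u)\le Cv\mu_p(v)$ whenever $1\le u\le v$.*

*Proof.* Part 1 is clear for nonamenable groups, since $\mu_p$ then has a positive limit. Suppose that $G$ is amenable and that the inequality fails for arbitrarily large $v$. For such $v$, choose $f\ge0$ with
$$\|f\|_p=1,\qquad|\operatorname{supp}f|\le Kv,\qquad\varepsilon:=\|\nabla f\|_p<\mu_p(v)/16.$$
Then $\varepsilon\to0$ as $v\to\infty$.

Put $\tau=v^{-1/p}$ and $\sigma=(Kv)^{-1/p}/16$. The function $(f-\tau)_+$ is supported on at most $v$ points, so its norm is at most $\varepsilon/\mu_p(v)\le1/16$. Also $\|\min(f,\sigma)\|_p\le1/16$. Subtracting these two functions from $f$ leaves $\phi=(\min(f,\tau)-\sigma)_+$, which satisfies
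$$0\le\phi\le\tau,\qquad 7/8\le\|\phi\|_p\le1,\qquad\|\nabla\phi\|_p\le\varepsilon.$$

By coarea and Hölder's inequality, some level set $A=\{f>\theta\}$ with $0<\theta<\sigma$ satisfies
$$b(A)\le\|\nabla f\|_1/\sigma\le(2\Delta Kv)^{1-1/p}\varepsilon/\sigma\le32\Delta Kv\varepsilon.$$
It contains $\operatorname{supp}\phi$, so $2^{-p}v\le|A|\le Kv$. Hence $b(A)/|A|\to0$.

Put $\phi_g(x)=\phi(x)\phi(g^{-1}x)$. The product rule and Minkowski's inequality give
$$\Big(\sum_g\|\phi_g\|_p^p\Big)^{1/p}=\|\phi\|_p^2\ge\frac{49}{64},\qquad\Big(\sum_g\|\nabla\phi_g\|_p^p\Big)^{1/p}\le2\varepsilon.$$
Let $\Gamma=\{g:|A\cap gA|>v\}$. Since $\phi_g$ is supported in $A\cap gA$,
$$\Big(\sum_{g\notin\Gamma}\|\phi_g\|_p^p\Big)^{1/p}\le\frac{2\varepsilon}{\mu_p(v)}\le\frac18.$$
It follows that $\sum_{g\in\Gamma}\|\phi_g\|_p^p\ge2^{-p}$. As $\|\phi_g\|_p^p\le|A\cap gA|/v^2$, we obtain
$$\mathcal E(A)\ge v\sum_{g\in\Gamma}|A\cap gA|\ge2^{-p}v^3\ge2^{-p}K^{-3}|A|^3.$$
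For large $v$, Lemma 3.1 shows that $G$ is virtually nilpotent. This proves part 1.

If $G$ is virtually nilpotent of growth degree $d\ge1$, part 2 follows from the classical estimate $\mu_p(v)\asymp v^{-1/d}$ (see [CSC]). Otherwise, part 1 gives $v_0$ such that $u\mu_p(u)\le16u\,\mu_p(16u)$ for $u\ge v_0$. Given $v\ge u\ge v_0$, iterate up to the first $j$ with $16^ju\ge v$. This yields $u\mu_p(u)\le16v\mu_p(v)$. Enlarging the constant covers $u<v_0$. ∎

We now recall Hume's profiles. For a finite induced subgraph $A$ and $f:A\to\mathbb R$, let $\nabla_Af(x)$ be the maximum of $|f(x)-f(y)|$ over neighbours $y\in A$ of $x$, with value zero at isolated vertices. Let $\bar f$ be the mean of $f$ on $A$.

Let $h_N^p(A)$ be the infimum of $\|\nabla_Af\|_p/\|f-\bar f\|_p$ over nonconstant $f$. Let $h_D^p(A)$ be the infimum of $\|\nabla_Af\|_p/\|f\|_p$ over nonzero $f$ vanishing at every vertex adjacent to $G\setminus A$, with $\inf\varnothing=\infty$. Put
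$$\Lambda^p(n)=\sup_{2\le|A|\le n}|A|\,h_N^p(A),\qquad D\Lambda^p(n)=\inf_{|A|\ge n}|A|\,h_D^p(A).$$

**Corollary 7.1.** *For every $(G,S)$ and $p\in[1,\infty]$ there is $C$ such that $\Lambda^p(n)\le C\,D\Lambda^p(n)$ for all $n\ge2$.*

*Proof.* Let $|A|=m$ and $|A'|=m'$, with $2\le m\le n\le m'$.

Suppose first that $p<\infty$. Extension by zero gives $h_D^p(A')\ge\mu_p(m')/\Delta$.

Let $f\ne0$ be supported on at most $m/2$ points of $G$, and let $f_g$ be the restriction to $A$ of its left translate by $g$. Then
$$\sum_g\|f_g\|_p^p=m\|f\|_p^p,\qquad\sum_g\|\nabla_Af_g\|_p^p\le m\|\nabla f\|_p^p.$$
So some nonzero $f_g$ has $\|\nabla_Af_g\|_p/\|f_g\|_p\le\|\nabla f\|_p/\|f\|_p$. It vanishes on at least half of $A$, so $\|f_g\|_p\le3\|f_g-\bar f_g\|_p$. Thus $h_N^p(A)\le3\mu_p(m/2)$. Now apply Theorem E(2) with $u=m/2$ and $v=m'$.

For $p=\infty$, let $\rho(m)$ be the least radius of a ball with at least $m$ points. Testing with the distance from a point of $A$ gives $h_N^\infty(A)\le2/\rho(m)$. Every point of $A'$ is joined within $A'$, by a path of length at most $\rho(m')$, to a vertex adjacent to $G\setminus A'$. Hence $h_D^\infty(A')\ge1/\rho(m')$.

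Packing $\lceil m'/m\rceil$ disjoint balls of radius $\rho(m)$ along a geodesic gives $\rho(m')\le6(m'/m)\rho(m)$. Therefore $m\,h_N^\infty(A)\le12m'\,h_D^\infty(A')$. ∎

## 8. Two remaining questions

By Theorems A and C, the least universal constant $C$ for which $I(n)\le CI_\uparrow(n)$ at *every* $n$ lies in $[\frac32,2]$. We do not know whether it equals $\frac32$. We also do not know whether Theorem B holds for every $\lambda>1$.
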